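# COVERING SPACES AND WAISTS OF 3-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

## Abstract

The waist of a closed Riemannian 3-manifold is the infimum, over all continuous maps to the plane, of the length of the longest fibre. We prove that every closed hyperbolic 3-manifold has a tower of finite-sheeted covers whose waists grow linearly in the covering degree. These covers are topological expanders of bounded geometry. We also prove that every closed 3-manifold, including the 3-sphere and the 3-torus, admits metrics of volume one and arbitrarily large waist. This answers a question of Guth in the negative. The proofs use Lackenby's method of making a curve split completely in a tower of covers, together with Property (T) and expander codes.

## 1. Introduction

One way to measure the complexity of a Riemannian manifold is to map it to a Euclidean space of lower dimension, and to ask how large some fibre must be. For maps from a 3-manifold to the line, a lower bound comes from the Cheeger constant. In a tower of finite-sheeted covers with Property $(\tau)$, this bound is proportional to the volume, and every closed hyperbolic 3-manifold has such a tower [17].

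Maps to the plane are much less well understood. For a closed Riemannian 3-manifold $N$, define the *waist*
$$W(N)=\inf_f\ \sup_{y\in\mathbb R^2}\ {\rm length}\big(f^{-1}(y)\big),$$
where $f$ ranges over all continuous maps $N\to\mathbb R^2$, and length means 1-dimensional Hausdorff measure. The waist of a cover is at most the covering degree times the waist of the base. Can it grow this fast? This is a 3-dimensional case of Gromov's problem of finding higher-dimensional analogues of expander graphs ([8], see also [9]). Property $(\tau)$ does not suffice. The covers of a connected sum of copies of $S^1\times S^2$ may be expanders, but they are thickened graphs, and their waists are bounded.

Our main result is that linear growth occurs over every closed hyperbolic 3-manifold.

**Theorem 1.1.** *Let $N$ be a closed hyperbolic 3-manifold, with a smooth triangulation. Then there are a tower of finite-sheeted covers $\dots\to N_2\to N_1\to N_0\to N$, with degrees tending to infinity, and a constant $c>0$, such that for each $i\ge1$:*

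*(i) $W(N_i)\ge c\,{\rm vol}(N_i)$;*

*(ii) every continuous map $N_i\to\mathbb R^2$ has a fibre that meets at least $c\,{\rm vol}(N_i)$ simplices of the lifted triangulation;*

*(iii) the cover $N_i\to N_0$ is regular.*

Simplicial complexes of bounded degree with the overlap property (ii) were constructed by Kaufman, Kazhdan and Lubotzky [11], and in all dimensions by Evra and Kaufman [4]. For manifolds, Bader and Sauer [2] proved that the waist in codimension two grows linearly in covers when the fundamental group has Property (T). Frączyk and Lowe [5] obtained waist inequalities for certain locally symmetric spaces of high dimension. None of this applies to 3-manifolds, since an infinite 3-manifold group never has Property (T) ([7], together with geometrisation).

The closest work in dimension three is that of Zung [22], who constructed 3-manifolds with large width over the plane, using manifolds that are rational expanders in all dimensions. To our knowledge, no sequence of closed 3-manifolds with bounded geometry and unbounded volume was previously known to have waist proportional to volume.

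Our second result concerns the following question, which Guth [10] raised for the 3-torus in connection with the systolic inequality. See also [18].

**Question 1.2.** *Let $N$ be a closed 3-manifold. Is there a constant $C$ such that $W(N,g)\le C\,{\rm vol}(N,g)^{1/3}$ for every Riemannian metric $g$ on $N$?*

Nabutovsky, Rotman and Sabourau [18] proved such a bound for a more flexible kind of sweepout, in which the parameter space is an arbitrary 2-complex. Alshawa and Cheng [1] showed that there is no such bound for sweepouts of the 3-sphere by single closed curves. This does not decide the question, since the fibres of a map may have many components. Zung's examples vary in topology, and he shows that their expansion forces a large amount of torsion in homology. We prove that the answer is negative for every $N$.

**Theorem 1.3.** *Every closed 3-manifold admits Riemannian metrics with volume one and arbitrarily large waist.*

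Both theorems come from a statement about cochains. All chains, cochains and homology groups in this paper have coefficients in $\mathbb F_2$. The *weight* $|\alpha|$ of a cellular cochain, or of any vector, is its number of non-zero entries. For a 1-cochain $\alpha$, let $\|\alpha\|$ be the minimum of $|\alpha+d\beta|$ over all 0-cochains $\beta$.

Let $\{K_i\}$ be a collection of connected covers of a finite complex, with finite degrees $n_i$. We say that it has *small-set expansion* if there are constants $\epsilon>0$ and $C\ge1$ such that the following hold on every $K_i$:

(S0) each 0-cochain $\beta$ satisfies $\min\{|\beta|,|\beta+1|\}\le C|d\beta|$;

(S1) each 1-cochain $\alpha$ with $\|\alpha\|\le\epsilon n_i$ satisfies $\|\alpha\|\le C|d\alpha|$.

**Theorem 1.4.** *There is a closed orientable triangulated 3-manifold $M$ with a tower of finite-sheeted regular covers $\{M_i\}$, of degrees tending to infinity, that has small-set expansion.*

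The starting point is an idea of Lackenby [13]. He arranges that the normal closure of the peripheral subgroup of a singular circle lies in every subgroup of a tower. The circle then splits completely: it has as many lifts as the cover has sheets. The lifts contribute to mod $p$ homology, which therefore grows linearly. In [14], he relates such homology to good codes.

We apply the same splitting to every component of a surgery link. The lifted meridians supply linearly many mod 2 homology classes in the link exterior, and the surgeries impose linear relations on them. Lackenby uses the Golod–Shafarevich inequality to show that the quotient by the peripheral subgroup has enough finite quotients. Since we are free to design the link, we can instead prescribe this quotient to be ${\rm SL}(3,\mathbb Z)$, and prescribe the relations to be the parity checks of an expander code. The code forces a small cochain that is nearly closed to vanish on nearly all the meridians. It then descends, approximately, to the quotient group, where Property (T) is available. Manifolds have been built from codes before, in higher dimensions, by Freedman and Hastings [6].

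Our towers do not exhaust the fundamental group. We make no claim about congruence covers, or about the analogue of Question 1.2 above dimension three.

## 2. Property (T) and small cochains

This section deals with the quotient group. All 2-cells are attached along edge loops.

**Theorem 2.1.** *Let $Z$ be a finite connected 2-complex whose fundamental group has Property (T). Then the collection of all connected finite-sheeted covers of $Z$ has small-set expansion.*

An inequality of this kind was proved for Ramanujan complexes in [11], and there is an integral analogue in [2]. Our argument is similar in spirit to Kun's [12]. It uses the following theorem of Ozawa [19], in which $*$ denotes the linear extension of $g\mapsto g^{-1}$.

**Theorem 2.2.** *Let $\Lambda$ be a group with Property (T), generated by $x_1,\dots,x_s$, and let $\Delta=\sum_j(1-x_j)^*(1-x_j)$. Then there are $0<\kappa\le1$ and finitely many $\xi_k\in\mathbb R[\Lambda]$ such that $\Delta^2-\kappa\Delta=\sum_k\xi_k^*\xi_k$.*

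Let $Q$ be a finite transitive right $\Lambda$-set, and let $\Lambda$ act on $\mathbb R^Q$ by $(gf)(q)=f(qg)$. The kernel of $\Delta$ consists of the constants, and by Theorem 2.2 its other eigenvalues are at least $\kappa$. So, writing $\bar f$ for the mean of $f$,
$$\sum_{q,j}\big(f(q)-f(qx_j)\big)^2\ \ge\ \kappa\sum_q\big(f(q)-\bar f\big)^2.\tag{1}$$
We set
$$P=1-\frac{\Delta}{4s}=\frac12+\frac1{4s}\sum_j(x_j+x_j^{-1}),\qquad \theta=1-\frac{\kappa}{4s}.$$

*Proof of Theorem 2.1.* We first reduce to the case where $Z$ has one vertex, by collapsing a maximal tree $T$. On any cover, a 1-cochain can be made to vanish on the lifts of $T$ by adding the coboundary of a 0-cochain supported on those lifts where it does not already vanish. This multiplies its weight by at most a constant. Likewise, a 0-cochain $\beta$ can be made constant on each lift of $T$ by changing at most a constant times $|d\beta|$ of its values. So (S0) and (S1) for the covers of $Z/T$ imply the same for the covers of $Z$.

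Suppose then that $Z$ has one vertex and edges $x_1,\dots,x_s$, and let $\Lambda=\pi_1(Z)$. Consider a connected cover with vertex set $Q$ of size $n$. Its edge $(q,j)$ runs from $q$ to $qx_j$. Condition (S0) follows by applying (1) to characteristic functions.

For (S1), take a 1-cochain $\alpha$ with $|\alpha|=\|\alpha\|$. Let the free group $F$ on $x_1,\dots,x_s$ act orthogonally on $\mathbb R^Q$ by
$$(x_jf)(q)=(-1)^{\alpha(q,j)}f(qx_j).$$
Regard $\Delta$ and $P$ as elements of $\mathbb R[F]$, acting in this way. Then $0\le P\le1$, and $P$ does not increase the supremum norm.

Lifting the identity in Theorem 2.2 to $\mathbb R[F]$ gives
$$\Delta^2-\kappa\Delta=\sum_k\xi_k^*\xi_k+\zeta,$$
where $\zeta$ is a fixed linear combination of differences $w-w'$ of words that are equal in $\Lambda$. The two paths from $q$ labelled $w$ and $w'$ cobound a lift of a fixed van Kampen diagram. If $d\alpha$ vanishes on the cells of this lift, then $((w-w')f)(q)=0$. So there is a constant $C_1$, independent of the cover, such that
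$$|\langle\zeta f,f\rangle|\le C_1|d\alpha|\quad\text{whenever }\|f\|_\infty\le1.$$

Let $f_k=P^k1$, and let
$$\mathcal E_k=\langle\Delta f_k,f_k\rangle=\sum_{q,j}\big(f_k(q)-(-1)^{\alpha(q,j)}f_k(qx_j)\big)^2.$$
The sequence $\mathcal E_k$ is non-increasing, and $\mathcal E_0=4|\alpha|$. Moreover,
$$\mathcal E_{k+1}\le\langle P\Delta f_k,f_k\rangle=\mathcal E_k-\frac{\langle\Delta^2f_k,f_k\rangle}{4s}\le\theta\mathcal E_k+\frac{C_1|d\alpha|}{4s}.$$
Hence
$$\mathcal E_k\le4\theta^k|\alpha|+C_1|d\alpha|/\kappa.\tag{2}$$
Put $C_2=16(1+s/\kappa)$, and fix $k$ with $4C_2\theta^k\le1/2$.

For each $l$, we have $\|f_l\|_2^2-\|f_{l+1}\|_2^2\le\mathcal E_l/(2s)\le2|\alpha|$. So $\|f_k\|_2^2\ge n-2k|\alpha|$. Let $a$ be the mean of the function $|f_k|$. By (1),
$$\sum_q\big(|f_k(q)|-a\big)^2\le\mathcal E_k/\kappa.$$
Therefore $na^2\ge n-(2k+4/\kappa)|\alpha|$. For a suitable $\epsilon>0$, the assumption $|\alpha|\le\epsilon n$ now gives $a\ge1/2$. In that case, at most $16\mathcal E_k/\kappa$ vertices have $|f_k(q)|<1/4$.

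Let $\beta$ be the characteristic function of the set where $f_k<0$. An edge $(q,j)$ in the support of $\alpha+d\beta$ contributes $(|f_k(q)|+|f_k(qx_j)|)^2$ to $\mathcal E_k$. So either it contributes at least $1/16$, or $|f_k(q)|<1/4$. It follows that
$$|\alpha|\le|\alpha+d\beta|\le C_2\mathcal E_k.$$
By (2) and the choice of $k$, we obtain $|\alpha|\le(2C_1C_2/\kappa)|d\alpha|$. $\square$

## 3. A system of parity checks

From now on, $\Lambda={\rm SL}(3,\mathbb Z)$. This group has Property (T), and we fix a presentation with generators $x_1,\dots,x_s$ and $r$ relators. Let $\Lambda_i$ be the kernel of reduction modulo $2^i$, let $Q_i=\Lambda/\Lambda_i$, and let $n_i=|Q_i|$.

Here we write down the relations that the meridians will satisfy. They are a variant of the expander codes of Sipser and Spielman [21]. Because linking numbers are symmetric, we must control a matrix and its transpose together.

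**Lemma 3.1.** *For all sufficiently large $m$, there are an $m\times m$ matrix $\Phi$ and an $m\times r$ matrix $\Psi$ over $\mathbb F_2$ such that:*

*(i) if $(u,y)\in\mathbb F_2^m\times\mathbb F_2^r$ is non-zero, then $|u|>m/10$ or $|\Phi u+\Psi y|>m/10$;*

*(ii) if $v\in\mathbb F_2^m$ is non-zero, then $|v|>m/10$ or $|\Phi^{T}v|>m/10$.*

*Proof.* The number $V$ of vectors in $\mathbb F_2^m$ with weight at most $m/10$ is at most $2^{0.47m}$, since the binary entropy of $1/10$ is less than $0.47$. Choose $\Phi$ and $\Psi$ uniformly at random. For fixed non-zero inputs, $\Phi u+\Psi y$ and $\Phi^Tv$ are each uniformly distributed. So the probability that (i) or (ii) fails is at most $(2^r+1)V^22^{-m}$, which tends to zero. $\square$

By (1), some power of $P$ has norm at most $1/40$ on the functions of mean zero on every $Q_i$. Its coefficients are non-negative rational numbers with sum one, and so it can be written as
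$$(g_1+\dots+g_m)/m,\qquad g_j\in\Lambda.$$
By repeating the list, we may assume that $m\ge2r$ and that Lemma 3.1 applies. Fix these elements, and the matrices $\Phi$ and $\Psi$.

Let $u$ and $v$ be functions $Q_i\times\{1,\dots,m\}\to\mathbb F_2$, and let $y$ be a function $Q_i\times\{1,\dots,r\}\to\mathbb F_2$. Define
$$H(u,y)(q,j)=\sum_k\Phi_{jk}\big(u(q,k)+u(qg_jg_k^{-1},k)\big)+\sum_l\Psi_{jl}\,y(q,l),$$
$$H'(v)(q,k)=\sum_j\Phi_{jk}\big(v(q,j)+v(qg_kg_j^{-1},j)\big).$$

**Proposition 3.2.** *If $|u|+|y|\le n_i/40$, then $|u|+|y|\le20|H(u,y)|$. If $|v|\le n_i/40$, then $|v|\le20|H'(v)|$.*

*Proof.* Form a bipartite graph with a left and a right copy of $Q_i$, in which an edge $(q,j)$ of colour $j$ joins the left vertex $q$ to the right vertex $qg_j$. Each vertex $w$ meets one edge of each colour. So $u$, viewed as a function on the edges, gives a vector $u_w\in\mathbb F_2^m$ at each $w$. Let $y_w=y(w,\cdot)$ if $w$ is a left vertex, and let $y_w=0$ otherwise. The value of $H(u,y)$ on an edge of colour $j$ is the sum, over its two endpoints $w$, of the $j^{\rm th}$ entry of $\Phi u_w+\Psi y_w$.

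Let $T$ be the set of vertices with $(u_w,y_w)\ne0$, and let $T_L$ and $T_R$ be its left and right parts. Then $|T|\le2(|u|+|y|)\le n_i/20$. Call an edge *internal* if both its endpoints lie in $T$, and let $e$ be the number of internal edges. Splitting the characteristic functions of $T_L$ and $T_R$ into constant and mean zero parts gives
$$e\le m\left(\frac{|T_L||T_R|}{n_i}+\frac{\sqrt{|T_L||T_R|}}{40}\right)\le\frac{m|T|}{40}.$$

Suppose that $w\in T$ meets $e_w$ internal edges. The support of $u$ consists of internal edges, and so $|u_w|\le e_w$. By Lemma 3.1, the vector $\Phi u_w+\Psi y_w$ is non-zero on at least $m/10-e_w$ edges that are not internal. The other endpoint of such an edge contributes nothing to $H(u,y)$. Summing over $w$, we find that
$$|H(u,y)|\ge m|T|/10-2e\ge m|T|/20.$$
On the other hand, $|u|+|y|\le e+r|T|\le m|T|$. This proves the first statement. The second follows in the same way, with $\Phi^T$ in place of $\Phi$ and with $y=0$. $\square$

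## 4. A link that splits completely

We now realise these checks in a 3-manifold.

**Proposition 4.1.** *There are a closed connected orientable 3-manifold $M$, a surjection $\pi_1(M)\to\Lambda$, and loops $a_1,\dots,a_m$, $b_1,\dots,b_m$, $c_1,\dots,c_r$ that normally generate its kernel, with the following property. Suitable lifts of these loops to the associated cover $\tilde M$ satisfy, in $H_1(\tilde M)$,*
$$\sum_k\Phi_{jk}(1+g_jg_k^{-1})\,\tilde b_k+\sum_l\Psi_{jl}\,\tilde c_l=0\qquad(1\le j\le m),\tag{3}$$
$$\sum_j\Phi_{jk}(1+g_kg_j^{-1})\,\tilde a_j=0\qquad(1\le k\le m).\tag{4}$$

*Proof.* Let $Y$ be the connected sum of $s$ copies of $S^1\times S^2$. Identify $\pi_1(Y)$ with the free group on $x_1,\dots,x_s$, and let $\tilde Y\to Y$ be the cover with deck group $\Lambda$, acting on the left. Choose disjoint simple closed curves $R_1,\dots,R_r$ representing the relators. Choose disjoint embedded discs $D'_1,\dots,D'_m$ missing these curves, and let $B_k=\partial D'_k$. Fix lifts $\tilde R_l$ and $\tilde D'_k$ to $\tilde Y$, and let $\tilde B_k=\partial\tilde D'_k$.

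For each $j$, make a list of *targets* in $\tilde Y$. It contains $\tilde B_k$ and $g_jg_k^{-1}\tilde B_k$ for each $k$ with $\Phi_{jk}=1$, and $\tilde R_l$ for each $l$ with $\Psi_{jl}=1$. Repetitions are kept. For every entry of every list, choose a tiny disc in $Y$ that crosses the image of the target transversely at its centre. These tiny discs are disjoint. The boundary of one centred on $B_k$ crosses $D'_k$ exactly once.

Pick distinct points $p_1,\dots,p_m$ away from all these curves and discs, with lifts $\tilde p_j$. For each target in the $j^{\rm th}$ list, join $p_j$ to the boundary of its tiny disc by an arc whose interior misses all the curves and discs. Choose the arc so that its lift from $\tilde p_j$ ends at a lifted disc centred on that target. This is possible because the complement in $\tilde Y$ of the lifted curves and discs is connected. By general position, the arcs are embedded, and disjoint except at the points $p_j$.

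Thicken the arcs at $p_j$ to narrow bands. Together with their tiny discs, they form an embedded disc $D_j$. The discs $D_1,\dots,D_m$ are pairwise disjoint. Let $A_j=\partial D_j$, let $\tilde D_j$ be the lift through $\tilde p_j$, and let $\tilde A_j=\partial\tilde D_j$.

Consider the link formed by all the $A_j$, $B_k$ and $R_l$, with meridians $a_j$, $b_k$ and $c_l$. Frame $A_j$ and $B_k$ using their discs, and frame $R_l$ arbitrarily. Let $M$ be the result of surgery on this framed link.

The homomorphism from the fundamental group of the link exterior to $\Lambda$ kills every peripheral subgroup. So, as in Proposition 4.2 of [13], each boundary torus lifts homeomorphically, once for each element of $\Lambda$. In particular, the cover of the exterior extends to a cover $\tilde M\to M$. Killing the meridians in $\pi_1(M)$ gives the quotient of $\pi_1(Y)$ by the components of the link, which is $\Lambda$. Hence the meridians normally generate the kernel.

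Let $\tilde a_j$, $\tilde b_k$ and $\tilde c_l$ be the meridians of $\tilde A_j$, $\tilde B_k$ and $\tilde R_l$. The interior of $\tilde D_j$ meets the lifted link once for each target in the $j^{\rm th}$ list, and nowhere else. Puncture it at these points, and cap off its outer boundary by a surgery disc. The resulting surface in $\tilde M$ gives (3).

If $\tilde D_j$ has a tiny disc centred on $g\tilde B_k$, then $g^{-1}\tilde A_j$ crosses $\tilde D'_k$ at the corresponding point. These are all the intersections of the interior of $\tilde D'_k$ with the lifted link. So $\tilde D'_k$ gives (4) in the same way. $\square$

Fix a smooth triangulation of $M$, and let $M_i=\Lambda_i\backslash\tilde M$. This is a regular cover of degree $n_i$.

*Proof of Theorem 1.4.* Homotope the loops of Proposition 4.1 to edge loops, and attach a 2-cell along each of them to the 2-skeleton of $M$. The resulting complex $Z$ has fundamental group $\Lambda$. Its cover $Z_i$ corresponding to $\Lambda_i$ has the same 1-skeleton as $M_i$. So Theorem 2.1 gives (S0) for $\{M_i\}$.

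Let $\alpha$ be a 1-cochain on $M_i$ with $|\alpha|=\|\alpha\|\le\epsilon n_i$. For $q\in Q_i$, let $v(q,j)$, $u(q,k)$ and $y(q,l)$ be the values of $\alpha$ on the images in $M_i$ of $q\tilde a_j$, $q\tilde b_k$ and $q\tilde c_l$. Each edge lies on a bounded number of these loops. Hence $|u|+|v|+|y|\le n_i/40$, provided that $\epsilon$ is small enough.

The left-hand sides of (3) and (4) bound fixed finite simplicial 2-chains in $\tilde M$. The entries of $H(u,y)$ and $H'(v)$ are the values of $d\alpha$ on the translates of the images of these chains in $M_i$. Each 2-simplex lies in a bounded number of the translates. So
$$|H(u,y)|+|H'(v)|\le C_3|d\alpha|$$
for some $C_3$ independent of $i$. By Proposition 3.2,
$$|u|+|v|+|y|\le20C_3|d\alpha|.$$

Now regard $\alpha$ as a cochain on $Z_i$. Its coboundary there has weight
$$|d\alpha|+|u|+|v|+|y|\le(1+20C_3)|d\alpha|.$$
The quantity $\|\alpha\|$ is the same for $Z_i$ as for $M_i$. So, after decreasing $\epsilon$ if necessary, (S1) for $\{Z_i\}$ gives (S1) for $\{M_i\}$. $\square$

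## 5. From expansion to long fibres

We begin with Gromov's filling argument ([8], see also [3]). It needs only small-set expansion, because the fillings can be built up in small steps.

**Proposition 5.1.** *There is a constant $c_0>0$ with the following property. Let $\Sigma$ be a triangulated 2-sphere, and let $\psi\colon C_k(\Sigma)\to C^{2-k}(M_i)$, for $0\le k\le2$, be linear maps with $d\psi=\psi\partial$. Suppose that $\psi$ vanishes on some vertex and sends the sum of the triangles to the constant function $1$. Then $|\psi(\sigma)|>c_0n_i$ for some simplex $\sigma$.*

*Proof.* Let $\epsilon$ and $C$ be the constants of small-set expansion. Choose $c_0$ so that $(C+1)c_0\le\epsilon$ and $(1+3C(2C+1))c_0<1$. Put $w=c_0n_i$, and suppose that $|\psi(\sigma)|\le w$ for all $\sigma$.

Let $v_0$ be a vertex with $\psi(v_0)=0$. For each vertex $v$, apply $\psi$ to an edge path from $v_0$ to $v$. This gives a 1-cochain with coboundary $\psi(v)$. It is independent of the path modulo coboundaries, as $H_1(\Sigma)=0$. Let $\alpha_v$ be a representative of least weight.

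We claim that $|\alpha_v|\le Cw$ for all $v$. This holds at $v_0$. If it holds at $v$, and $v'$ is adjacent to $v$, then $|\alpha_{v'}|\le(C+1)w\le\epsilon n_i$. So (S1) gives $|\alpha_{v'}|\le C|\psi(v')|\le Cw$. The claim follows by induction.

For an edge $e$ with endpoints $v$ and $v'$, the cochain $\psi(e)+\alpha_v+\alpha_{v'}$ is a coboundary of weight at most $(2C+1)w$. By (S0), it equals $d\beta_e$ for some $\beta_e$ of weight at most $C(2C+1)w$.

For each triangle $t$, the 0-cochain $\psi(t)+\sum_{e\subset t}\beta_e$ is then a cocycle of weight less than $n_i$. As $M_i$ is connected and has at least $n_i$ vertices, this cocycle is zero. Summing over $t$, each $\beta_e$ occurs twice, and we obtain $1=0$. $\square$

To apply this, we must allow for fibres that have small total length but very many tiny components. We also allow the map to $M_i$ to be only partially defined, which is needed for Theorem 1.3.

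**Theorem 5.2.** *Fix a Riemannian metric on $M$, and lift it to each $M_i$. Then there is a constant $c>0$ with the following property. Let $N$ be a closed Riemannian 3-manifold, let $E\subset U\subset N$ with $E$ compact and $U$ open, and let $h\colon U\to M_i$ be a smooth map whose derivative has norm at most $1$. Suppose that:*

*(a) $h(U-E)$ misses the 1-skeleton of $M_i$, and each vertex of $M_i$ is a regular value with an odd number of preimages;*

*(b) $U$ contains every point at distance at most $n_i+1$ from $E$;*

*(c) if a loop in $U-E$ can be covered by $n_i$ balls of radius $1$ in $N$, then its image is null-homotopic in the complement of the 1-skeleton.*

*Then $W(N)\ge cn_i$.*

*Proof.* Choose $0<\delta\le1/10$, independent of $i$, so that every subset of $M_i$ with diameter at most $2\delta$ lies in the open star of a vertex. Let $c\le\delta/2$, and put $\ell=cn_i$. Suppose that $f\colon N\to\mathbb R^2$ is continuous and that all its fibres have length at most $\ell$. We will reach a contradiction when $c$ is small.

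*Step 1. Cutting $N$ into pieces.*

Let $X_y$ be the union of the components of $f^{-1}(y)$ that have diameter at least $\delta$. An open ball of radius $\delta/2$ centred on $X_y$ meets the fibre in length at least $\delta/2$. So a maximal $\delta$-separated subset of $X_y$ has at most $2\ell/\delta$ points. Hence the $\delta$-neighbourhood of $X_y$ is covered by at most $2\ell/\delta$ balls of radius $2\delta$.

There is a closed disc $V_y$ centred at $y$ such that every component of $f^{-1}(V_y)$ has diameter at most $\ell+\delta$, and every component of diameter greater than $\delta$ lies in the $\delta$-neighbourhood of $X_y$. For otherwise, we could shrink the disc to $y$ and take a Hausdorff limit of offending components. The limit would be a connected subset of the fibre. It would either have diameter greater than $\ell$, or have diameter at least $\delta$ without lying in $X_y$. Both are impossible.

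By compactness, there is an $\eta>0$ such that each subset of $f(N)$ with diameter at most $3\eta$ lies in some $V_y$. Choose a smooth map $f'$ within $\eta$ of $f$. Take a large triangle containing $f'(N)$ in its interior, and subdivide it into simplices of diameter at most $\eta$, all transverse to $f'$. Cone off its boundary to obtain a triangulated sphere $\Sigma$.

For a $k$-simplex $\sigma$ of $\Sigma$, call each component of $f'^{-1}(\sigma)$ a *piece over* $\sigma$. It is a compact $(k+1)$-manifold with corners. Call it *small* if its diameter is at most $\delta$, and *large* otherwise. Since $f'^{-1}(\sigma)$ lies in some $f^{-1}(V_y)$, every piece has diameter at most $\ell+\delta\le n_i$. Also,
$$\text{the large pieces over }\sigma\text{ are covered by at most }2\ell/\delta\text{ balls of radius }2\delta.\tag{5}$$
In particular, each piece can be covered by $n_i$ balls of radius $1$.

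*Step 2. Intersection cochains.*

Call a piece *remote* if it misses $E$. Let $\mathcal P_k$ be the vector space with basis the non-remote pieces over $k$-simplices. For such a piece $p$ over $\sigma$, let $\partial p$ be the sum of the non-remote pieces that lie in $p$ and are over facets of $\sigma$. Then $\partial^2=0$. Sending $\sigma$ to the sum of the non-remote pieces over it defines a chain map $\pi\colon C_*(\Sigma)\to\mathcal P_*$.

The union $K$ of the non-remote pieces is a compact neighbourhood of $E$, within distance $n_i$ of $E$. By (b), $h$ is defined on $K$, and it does not increase the distance between points of $K$ that are at most $1$ apart.

Perturb $h$ by less than $\delta/2$, so that on each stratum of each piece in $K$ it is transverse to every simplex of $M_i$. Make the perturbation so $C^1$-small that each vertex still has an odd number of preimages in $K$, and so that the images of the remote pieces in $K$ move within the complement of the 1-skeleton.

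For a piece $p\subset K$ over a $k$-simplex, define $\iota(p)\in C^{2-k}(M_i)$ by letting $\iota(p)(\tau)$ be the parity of the number of points in $p\cap h^{-1}(\tau)$. If $\tau$ has dimension $3-k$, then $p\cap h^{-1}(\tau)$ is a compact 1-manifold. Counting its endpoints shows that $d\iota(p)$ is the sum of $\iota(p')$ over all pieces $p'\subset p$ over facets.

A remote piece $p'\subset K$ has $\iota(p')=0$. Over an edge, this follows from (a). Over a vertex, $p'$ is a circle, and it follows from (c). Thus $d\iota=\iota\partial$ on $\mathcal P_*$. By (a), the map $\iota\pi$ sends the sum of the triangles to $1$. It vanishes on the cone vertex.

*Step 3. Removing the small pieces.*

The small pieces span a subcomplex of $\mathcal P_*$. For a small piece $p$, the set $h(p)$ has diameter at most $2\delta$. So the vertices whose open stars contain $h(p)$ span a simplex $\tau_p$.

Let $\mathcal A^*(p)$ be the complex of cochains supported on simplices having $\tau_p$ as a face. It computes the compactly supported cohomology of the open star of $\tau_p$, which is an open 3-ball. So its cohomology vanishes in degrees $0$, $1$ and $2$. We have $\iota(p)\in\mathcal A^*(p)$, and $\mathcal A^*(p')\subset\mathcal A^*(p)$ whenever $p'\subset p$.

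We construct linear maps $D\colon\mathcal P_k\to C^{1-k}(M_i)$ such that
$$\iota(p)=dD(p)+D(\partial p)\quad\text{and}\quad D(p)\in\mathcal A^*(p)\tag{6}$$
for every small piece $p$.

- If $p$ is over a vertex, then $\iota(p)$ is a 2-cocycle in $\mathcal A^*(p)$. Let $D(p)$ be a primitive in $\mathcal A^*(p)$.
- If $p$ is over an edge, then $\iota(p)+D(\partial p)$ is a 1-cocycle in $\mathcal A^*(p)$. Again let $D(p)$ be a primitive in $\mathcal A^*(p)$.
- If $p$ is over a triangle, then $\iota(p)+D(\partial p)$ is a 0-cocycle in $\mathcal A^*(p)$, and so is zero. Let $D(p)=0$.

Set $D=0$ on the large pieces, and define
$$\psi=(\iota+dD+D\partial)\pi.$$
Then $d\psi=\psi\partial$, and $\psi$ vanishes on the cone vertex. It still sends the sum of the triangles to $1$, since this sum is a cycle.

By (6), only large pieces contribute to $\psi(\sigma)$. A large piece $p$ contributes $\iota(p)+D(\partial p)$, which is supported in vertex stars that meet $h(p)$. The intersection of $K$ with each ball in (5) has image of diameter at most $5\delta$. The number of simplices in the stars meeting such a set is bounded independently of $i$. Hence $|\psi(\sigma)|\le C_4\ell$ for all $\sigma$, where $C_4$ depends only on $M$, its metric and its triangulation. If $c\le c_0/C_4$, this contradicts Proposition 5.1. $\square$

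## 6. Towers of hyperbolic 3-manifolds

The passage to an arbitrary closed hyperbolic 3-manifold uses the following theorem of Liu and Sun [16].

**Theorem 6.1.** *Let $N$ be a closed oriented hyperbolic 3-manifold, and let $M$ be any closed connected oriented 3-manifold. Then some finite-sheeted cover of $N$ admits a degree one map to $M$.*

*Proof of Theorem 1.1.* Apply Theorem 6.1 to an orientable cover of $N$ and to the manifold $M$ of Section 4. We obtain a finite-sheeted cover $N_0\to N$ and a degree one map $h\colon N_0\to M$. We may assume that $h$ is smooth and that the vertices of $M$ are regular values. Scale the metric on $M$ so that the derivative of $h$ has norm at most $1$.

Let $N_i\to N_0$ be the pull-back of $M_i\to M$. A degree one map is surjective on fundamental groups. So $N_i$ is a connected regular cover of degree $n_i$, which gives (iii). The lifted map $N_i\to M_i$ has degree one, and it satisfies the hypotheses of Theorem 5.2 with $E=U=N_i$. Since ${\rm vol}(N_i)=n_i{\rm vol}(N_0)$, this gives (i).

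For (ii), suppose that each fibre of $f\colon N_i\to\mathbb R^2$ meets at most $\ell$ closed simplices. In Step 1 of the proof of Theorem 5.2, choose $V_y$ instead so that $f^{-1}(V_y)$ meets only those simplices that $f^{-1}(y)$ meets. There are no remote pieces, and so Step 2 needs no estimate on their size. The map $\iota\pi$ satisfies the hypotheses of Proposition 5.1. The image of each simplex of $N_i$ meets a bounded number of simplices of $M_i$. So $|\iota\pi(\sigma)|\le C_5\ell$ for all $\sigma$, with $C_5$ independent of $i$. Therefore $\ell\ge c_0n_i/C_5$. $\square$

## 7. Metrics on a fixed 3-manifold

It remains to transfer the lower bound to a manifold of prescribed topology. We perform surgery inside tubes that have negligible volume, but are too long for a short curve to wind around. Surgery in thin tubes was used by Papasoglu and Swenson [20] for the corresponding problem about separating surfaces.

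**Theorem 1.3.** *Every closed 3-manifold admits Riemannian metrics with volume one and arbitrarily large waist.*

*Proof.* Let $N$ be a closed 3-manifold. Fix a metric on $M$, and let $g_0$ be its lift to $M_i$. By the Lickorish–Wallace theorem [15], there is a non-empty link $L\subset M_i$ whose exterior is diffeomorphic to a link exterior in $S^3$. This exterior embeds in a ball, and hence in $N$.

Isotope $L$ off the 1-skeleton, and choose a tubular neighbourhood that also misses the 1-skeleton. On each of its components, take a coordinate $z\in\mathbb R/\mathbb Z$ along the core, and polar coordinates $(\rho,\phi)$ on the normal disc. For small $\eta>0$, put $t=\log(\eta/\rho)$. We regard points outside the tubes as having $t<0$. Define subsets of $M_i-L$ by
$$E=\{t\le2\},\qquad U=\{t<4\},\qquad X=\{t\le5\}.$$
Then $X$ is an exterior of $L$, and we identify it with a submanifold of $N$.

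Let $\chi\colon\mathbb R\to[0,1]$ be a smooth function that is $0$ for $t\le0$ and $1$ for $t\ge1$. Put $\lambda=3n_i$, and give $X$ the metric
$$g=g_0+\chi(t)\,\lambda^2(dz^2+dt^2).$$
On the region $0\le t\le5$, this is at most a constant times $\lambda^2dz^2+\lambda^2dt^2+\eta^2d\phi^2$, where the constant does not depend on $\eta$. So, for $\eta$ small enough, this region has volume at most $1$.

Extend $g$ smoothly over $N$. Then multiply it by a positive function that equals $1$ on $X$ and is very small outside a thin collar of $X$, so that $N-X$ has volume at most $1$. Continuing to write $g$ for this metric, we have
$${\rm vol}(N,g)\le n_i{\rm vol}(M)+2.$$

Let $h\colon U\to M_i$ be the inclusion. We check the hypotheses of Theorem 5.2. The derivative of $h$ has norm at most $1$, since $g\ge g_0$. Condition (a) holds because $U-E$ lies in the tubes. Any path from $E$ to $N-U$ crosses the region $2\le t\le4$, and so has length at least $2\lambda>n_i+1$. This gives (b).

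A ball of radius $1$ that meets $U-E$ lies in one component of the region $1<t<5$, since $\lambda>2$. So the values of $z$ on it lie in an arc of length at most $2/\lambda$. If a loop in $U-E$ is covered by $n_i$ such balls, then its projection to $\mathbb R/\mathbb Z$ has measure at most $2/3$. The loop is therefore null-homotopic in its tube in $M_i$. This gives (c).

By Theorem 5.2, $W(N,g)\ge cn_i$, with $c$ independent of $i$. After rescaling $g$ to have volume one, the waist is at least
$$\frac{cn_i}{\big(n_i{\rm vol}(M)+2\big)^{1/3}},$$
which tends to infinity with $i$. $\square$
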